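\documentclass[a4paper,11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\irr}{\operatorname{irr}}
\newcommand{\uirr}{\operatorname{uni.irr}}
\newcommand{\gon}{\operatorname{gon}}
\newcommand{\cg}{\operatorname{cov.gon}}
\newcommand{\Sym}{\operatorname{Sym}}

\theoremstyle{definition}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Rmk}[Thm]{Remark}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Question}[Thm]{Question}

\title{Covering gonality and points of bounded degree on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Abramovich--Harris and Frey, a curve over a number field with infinitely many points of degree $d$ has gonality at most $2d$. We extend the geometric part of this theorem to all surfaces, with a polynomial bound. If a subvariety of $\Sym^dS$ is not of general type and its incidence variety is irreducible and dominates $S$, then $\cg(S)\le 5000\,d^4$. It follows that, under the Bombieri--Lang conjecture, the same inequality holds for every surface over a number field whose points of degree at most $d$ are Zariski dense. In dimension $n$ we obtain the bound $c_nd^{2n^2}$, unless the variety is dominated by a cover of degree at most $d$ of an $n$-fold that is not of general type.
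\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Varieties are irreducible, and they are complex unless a number field is specified. The covering gonality of a projective variety $X$ is
\[
\cg(X):=\min\left\{c\ \middle|\ \text{a general point of $X$ lies on a curve of gonality $c$}\right\},
\]
where the gonality of a curve is that of its normalization. The degree of irrationality $\irr(X)$ is the least degree of a dominant rational map $X\dashrightarrow\PP^{\dim X}$. We refer to \cite{BDELU, CM25} for these invariants.

For curves, gonality has an arithmetic meaning. Abramovich and Harris \cite{AH91} and Frey \cite{Fr94} showed that a curve $C$ over a number field with infinitely many points of degree at most $d$ satisfies
\[
\gon(C)\le 2d.
\]
The proof has two steps. By Faltings' theorem, such points come from a pencil of divisors or from an abelian variety of effective divisor classes. A geometric argument then turns the abelian variety into a pencil of degree at most $2d$. The second step is needed because the points do not always come from a map of degree at most $d$ to a rational or elliptic curve \cite{DF93}. See \cite{KV25, VV} for later developments.

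It is a basic problem whether a dense set of points of degree $d$ on a surface likewise forces the surface to be covered by curves of small gonality. Extending the theory from curves to surfaces was the subject of the 2024 AIM workshop \emph{Degree $d$ points on algebraic surfaces}, and products of curves are studied in \cite{BFGPRV}. The first step is now the Bombieri--Lang conjecture, which provides a subvariety $W\subset\Sym^dS$ that is not of general type. The second step is a problem of complex geometry, and the Abel--Jacobi map no longer solves it. Nor can one simply pull back curves from $W$. For instance, $W$ could be a Calabi--Yau variety, or an abelian variety of large dimension, whose covering gonality can be arbitrarily large \cite{Vo18}.

In this paper we carry out the second step. Call $W\subset\Sym^dX$ a \emph{sweeping family of degree $d$} if its general cycle is reduced and its incidence variety is irreducible and dominates $X$. In Theorem~\ref{surface} we prove that a smooth projective surface $S$ carrying a sweeping family of degree $d$ that is not of general type satisfies
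\[
\cg(S)\le 5000\,d^4.
\]
In particular, this holds whenever $S$ is dominated by a degree $d$ cover of a variety of Kodaira dimension zero, of any dimension (Corollary~\ref{cover}). Theorem~\ref{structure} is more precise when $W$ dominates no positive-dimensional variety of general type. In that case $S$ is dominated by a surface $S'$ such that either $\irr(S')\le10^8d^8$, or $S'$ has a map of degree at most $d$ onto a surface of Kodaira dimension $0$ or $1$.

The closest earlier results concern the Kodaira dimension of symmetric powers and of their subvarieties. Arapura and Archava \cite{AA03} proved that $\Sym^dX$ is of general type if $X$ is of general type and $\dim X\ge2$. Cadorel, Campana and Rousseau \cite{CCR22} treated subvarieties of $\Sym^dX$ under positivity hypotheses relative to a given polarization, such as those satisfied by general hypersurfaces of large degree. To our knowledge, no bound for the covering gonality of an arbitrary surface in terms of $d$ was known, even under the Bombieri--Lang conjecture.

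We next consider a variety $X$ of any dimension $n$ carrying a sweeping family of degree $d$ that is not of general type. Theorem~\ref{higher} shows that either
\[
\cg(X)\le c_n\,d^{2n^2},
\]
or $X$ is dominated by a cover of degree at most $d$ of an $n$-fold that is not of general type. We do not know how to remove the second alternative when $n\ge3$. For $d=1$, doing so would bound the covering gonality of all Calabi--Yau threefolds.

These geometric theorems are unconditional. Their arithmetic consequence, Theorem~\ref{arith}, assumes the Bombieri--Lang conjecture. Already for $d=1$, its conclusion is an open case of that conjecture. We do not claim that the exponents are optimal.

The proof rests on a dichotomy. Two points of a general cycle of $W$ may determine each other up to finitely many choices. In that case we group the points into blocks and pass to the variety of blocks. Otherwise, we look for a section of $2K\boxtimes2K$ that vanishes to high order along the diagonal but not on the pairs of points of the cycle. Such a section bounds the ramification of the incidence variety over $W$, and this forces $K_W$ to be big. If no such section exists, a dimension count produces a small set of very general points with the Cayley--Bacharach property for $|2K|$. Reider's method \cite{Re88, BS91} then gives curves of low degree. The use of divisors through the diagonal to control ramification appears in \cite{HT12} for curves and in \cite{CCR22} for symmetric powers. Finding the divisor by counting parameters is the usual device of Diophantine approximation.

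\medskip

Section 2 contains the reduction by blocks, and Section 3 gives a criterion for a sweeping family to be of general type. We apply the criterion to surfaces in Section 4 and to higher dimensions in Section 5. Section 6 deals with number fields.

\section{Sweeping families of zero-cycles}

Let $X$ be a smooth projective variety of dimension $n\ge1$. We write $P_m(X)=h^0(X,mK_X)$. If $X'\dashrightarrow X$ is dominant and generically finite of degree $a$, then
\begin{equation}\label{cgcover}
\cg(X)\le\cg(X')\le a\cg(X).
\end{equation}

Curves on $X$ form countably many families. Hence there is a countable union $\Sigma_X$ of proper closed subsets such that every irreducible curve $C\not\subset\Sigma_X$ moves in a covering family of curves with the same gonality and the same geometric genus $g$. For such a curve,
\begin{equation}\label{moving}
\gon(C)\ge\cg(X),\qquad K_X\cdot C\le 2g-2.
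\end{equation}
If $K_X$ is big, we enlarge $\Sigma_X$ so that also $K_X\cdot C>0$.

Let $W\subset\Sym^dX$ be a subvariety whose general cycle is reduced. The pairs $(w,x)$, with $w\in W$ reduced and $x\in w$, form an \'etale cover of degree $d$ of an open subset of $W$. This is the incidence variety. Thus $W$ is a sweeping family when this cover is irreducible and dominates $X$. In that case $\dim W\ge n$. The Galois closure $\widehat W$ of the cover has $d$ dominant maps
\[
x_1,\ldots,x_d:\widehat W\longrightarrow X,
\]
which the Galois group permutes transitively. We call $W$ \emph{nondegenerate} if the image of $(x_i,x_j)$ in $X\times X$ has dimension greater than $n$ for all $i\ne j$. These notions depend only on the birational class of $X$.

\begin{Lem}\label{fromcover}
Let $Y\dashrightarrow Z$ be a dominant, generically finite map of varieties of degree $d$, and assume that $Y$ dominates $X$. Then $Z$ dominates a sweeping family on $X$ whose degree divides $d$.
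\end{Lem}

\begin{proof}
Replace $Y$ by the closure of its image in $Z\times X$. Its degree $d'$ over $Z$ divides $d$. Let $W$ be the closure of the image of $Z\dashrightarrow\Sym^{d'}X$, $z\mapsto Y_z$. The incidence variety of $W$ is dominated by $Y$, so it is irreducible and dominates $X$.
\end{proof}

\begin{Lem}\label{blocks}
Let $W$ be a sweeping family of degree $d$ on $X$. There are a factorization $d=ae$ and dominant maps of smooth projective $n$-folds
\[
X\dashleftarrow X'\dashrightarrow T,\qquad \deg(X'/T)=a,
\]
such that $W$ is birational to a nondegenerate sweeping family of degree $e$ on $T$.
\end{Lem}

\begin{proof}
Write $i\sim j$ if the image of $(x_i,x_j)$ has dimension $n$. This means that $x_i^*\mathbb C(X)$ and $x_j^*\mathbb C(X)$ have the same algebraic closure in $\mathbb C(\widehat W)$. So $\sim$ is an equivalence relation, and it is preserved by the Galois group $G$. By transitivity there are $e$ classes, all of the same size $a$.

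For a class $J$, put
\[
t_J=\sum_{j\in J}x_j:\widehat W\longrightarrow\Sym^aX.
\]
The group $G$ permutes these maps transitively, so their images have the same closure $T_0$. It has dimension $n$. Let $T$ be a resolution of $T_0$, and let $X'$ be a resolution of the closure of the image of $(x_1,t_J)$, where $1\in J$. The stabilizer of $J$ acts transitively on $J$. Hence the fiber of $X'$ over a general $t\in T_0$ consists of the $a$ points of $t$. Clearly $X'$ dominates $X$.

At a general point of $\widehat W$ the $e$ cycles $t_J$ are distinct. Their unordered collection is $G$-invariant and determines $\sum x_i$. It therefore defines a generically injective map $W\dashrightarrow\Sym^eT$, whose image is a sweeping family.

Finally, let $i\in J$ and $j\in J'\ne J$. The pair $(t_J,t_{J'})$ determines $(x_i,x_j)$ up to finitely many choices, so its image has dimension greater than $n$.
\end{proof}

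We say that a variety \emph{has no quotient of general type} if it dominates no positive-dimensional variety of general type. Rationally connected varieties and varieties of Kodaira dimension zero have this property, since they are special in the sense of Campana \cite{Ca04}.

\section{A criterion for general type}

In this section $T$ is a smooth projective $n$-fold of general type, $K=K_T$, and $\Delta\subset T\times T$ is the diagonal. We fix $e\ge1$ and set
\[
M=4e-3,\qquad \theta=\frac{4e-4}{4e-3}<1,\qquad
U=H^0\bigl(T\times T,\ (2K\boxtimes 2K)\otimes\mathcal I_\Delta^M\bigr).
\]

\begin{Lem}\label{ramification}
Let $s\in U$. Let $Y$ be a smooth projective variety with a morphism $Y\to\Sym^eT$, and assume that the general cycle $\sum x_i$ satisfies $s(x_i,x_j)\ne0$ for all $i\ne j$. Let $\pi:I\to Y$ be the normalization of $Y$ in the incidence cover, which may be disconnected. Let $R$ be the ramification divisor of $\pi$ and let $x:I\to T$ be the natural morphism. Then
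\[
\theta\,\pi_*x^*K-\pi_*R
\]
is pseudoeffective.
\end{Lem}

\begin{proof}
The general cycle is reduced because $s$ vanishes on $\Delta$. Let $q:\widehat Y\to Y$ be the normalization of a dominating component of $Y\times_{\Sym^eT}T^e$. It is a finite Galois cover with morphisms $x_1,\ldots,x_e:\widehat Y\to T$. The product
\[
\sigma=\prod_{i\ne j}s(x_i,x_j)
\]
over ordered pairs is a nonzero section of $4(e-1)\sum_ix_i^*K$. We claim that
\begin{equation}\label{divisor}
\operatorname{div}(\sigma)\ge M\,q^*\pi_*R.
\end{equation}

Let $P\subset\widehat Y$ be a prime divisor. Its inertia group is cyclic, say of order $m$ with generator $\tau$. Let $\ell_1,\ell_2,\ldots$ be the lengths of the orbits of $\tau$ on $\{1,\ldots,e\}$. The coefficient of $P$ in $q^*\pi_*R$ is $m\sum_\nu(\ell_\nu-1)$.

Suppose that $i\ne j$ lie in one orbit, of length $\ell$. Since $\tau$ fixes $P$ pointwise, $x_i=x_j$ on $P$. Let $f$ be a function that is regular at the generic point of $x_i(P)$. Then $f(x_i)-f(x_j)$ vanishes on $P$ and is invariant under $\tau^\ell$. As $\tau$ acts on the conormal line of $P$ by a primitive $m$-th root of unity, the order of vanishing is at least $m/\ell$. These differences generate the pullback of $\mathcal I_\Delta$, so
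\[
\operatorname{ord}_Ps(x_i,x_j)\ge Mm/\ell.
\]
The orbit contains $\ell(\ell-1)$ ordered pairs, and hence contributes at least $Mm(\ell-1)$ to $\operatorname{ord}_P\sigma$. This proves \eqref{divisor}.

Now push \eqref{divisor} forward to $Y$, and use $q_*\sum_ix_i^*K=(\deg q)\,\pi_*x^*K$.
\end{proof}

We need two positivity theorems. By \cite{BDPP}, a smooth projective variety that is not uniruled has pseudoeffective canonical class. By \cite[Theorem 1.2]{CP19}, on such a variety every torsion-free quotient of $\Omega^1$ has pseudoeffective determinant.

\begin{Prop}\label{big}
Let $W$ be a sweeping family of degree $e$ on $T$. Assume that some $s\in U$ satisfies $s(x_i,x_j)\not\equiv0$ on $\widehat W$ for all $i\ne j$. Then $W$ is of general type.
\end{Prop}

\begin{proof}
We first show that $W$ is not uniruled. Otherwise there is a nonconstant morphism $\PP^1\to W$ through a very general point $w$. All points of the cycle $w$ lie outside $\Sigma_T$, and $s$ vanishes on no pair of them. Lemma~\ref{ramification} with $Y=\PP^1$ gives
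\[
\deg R\le\theta\deg x^*K.
\]
Let $C$ be a component of the smooth curve $I$. Its image in $T$ contains a point of $w$. If $x|_C$ is nonconstant, then \eqref{moving} and the Riemann--Hurwitz formula give
\[
\deg R|_C\ge 2g(C)-2\ge\deg x^*K|_C>0.
\]
If $x|_C$ is constant, then $\deg R|_C\ge0=\deg x^*K|_C$. The first case occurs for at least one component. Thus $\deg R\ge\deg x^*K>0$, which contradicts $\theta<1$.

Now let $Y$ be a resolution of $W$, let $\pi:I\to Y$ be as in Lemma~\ref{ramification}, and put $B=\pi_*x^*K$. A resolution $\widetilde I$ of $I$ is not uniruled, since it is generically finite over $Y$. It dominates $T$, so $x^*\Omega^1_T$ is a subsheaf of $\Omega^1_{\widetilde I}$. The torsion of the quotient has effective determinant, and the quotient modulo torsion has pseudoeffective determinant. Hence $K_{\widetilde I}-x^*K$ is pseudoeffective. So is its direct image
\[
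eK_Y+\pi_*R-B.
\]
Adding the class in Lemma~\ref{ramification}, we find that $eK_Y-(1-\theta)B$ is pseudoeffective.

It remains to see that $B$ is big. Write $K\sim_{\mathbb Q}A+E$ with $A$ ample and $E$ effective. The map $\widehat Y\to T^e$ is generically finite onto its image, and each $x_i$ is dominant. Therefore $\sum_ix_i^*K$ is big, and so is its direct image $(\deg q)B$.
\end{proof}

The next theorem provides the section $s$.

\begin{Thm}\label{criterion}
Let $k\ge2$ be an integer with the following properties.
\begin{enumerate}[(a)]
\item There is a countable union $\Sigma$ of proper closed subsets of $T$ such that any $k$ distinct points of $T\setminus\Sigma$ impose independent conditions on $|2K|$.
\item The plurigenera of $T$ satisfy
\[
\sum_{j=0}^{4e-4}\binom{j+n-1}{n-1}P_{(4n-3)j+4}<k\,P_2.
\]
\end{enumerate}
Then every nondegenerate sweeping family of degree $e$ on $T$ is of general type.
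\end{Thm}

\begin{proof}
Put $V=H^0(T,2K)$, so that $U\subset V\otimes V$. We first bound the codimension of $U$.

By (a), the bicanonical map is generically finite. Choose $u_0,\ldots,u_n\in V$ such that the ratios $u_i/u_0$, $1\le i\le n$, are algebraically independent, and set
\[
\alpha_i=u_0^2\,d(u_i/u_0)\in H^0\bigl(T,\Omega^1_T(4K)\bigr).
\]
Taking the wedge product with each choice of $n-1$ of the $\alpha_i$ defines an injection
\[
\Omega^1_T\hookrightarrow\OO_T\bigl((4n-3)K\bigr)^{\oplus n}.
\]
Since $\mathcal I_\Delta^j/\mathcal I_\Delta^{j+1}\simeq\Sym^j\Omega^1_T$, condition (b) gives
\begin{equation}\label{codim}
\operatorname{codim}U\le\sum_{j=0}^{M-1}h^0\bigl(T,(\Sym^j\Omega^1_T)(4K)\bigr)<k\,P_2.
\end{equation}

Let $\Gamma\subset T\times T$ be a subvariety of dimension greater than $n$ that dominates both factors. We claim that some element of $U$ does not vanish on $\Gamma$.

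The set $\Gamma\cap(T\times\Sigma)$ is a countable union of proper closed subsets of $\Gamma$. Hence, for very general $y\in T$, the fiber $\Gamma_y$ of the first projection contains infinitely many points outside $\Sigma$. Very general points are Zariski dense, so we can choose $P_2$ such points $y_\mu$ that impose independent conditions on $V$. For each $\mu$, choose distinct points
\[
z_{\mu1},\ldots,z_{\mu k}\in\Gamma_{y_\mu}\setminus\Sigma.
\]
By (a), the $kP_2$ points $(y_\mu,z_{\mu\nu})$ of $\Gamma$ impose independent conditions on $V\otimes V$. By \eqref{codim}, they cannot all be common zeros of $U$. This proves the claim.

Let $W$ be a nondegenerate sweeping family of degree $e$. The claim applies to the closure of the image of each $(x_i,x_j)$ with $i\ne j$. Thus a general $s\in U$ satisfies the hypothesis of Proposition~\ref{big}.
\end{proof}

\section{Surfaces}

\begin{Prop}\label{curves}
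Let $T$ be a minimal surface of general type carrying a nondegenerate sweeping family of degree $e$ that is not of general type. Put $k=800e^4$. Then either $K_T^2\le4k$, or there is an irreducible curve $C\not\subset\Sigma_T$ with $K_T\cdot C\le2k$.
\end{Prop}

\begin{proof}
Write $K=K_T$ and assume $K^2>4k$. For $m\ge2$ we have
\[
P_m=\binom m2K^2+\chi(\OO_T)\le\binom m2P_2.
\]
With $M=4e-3$,
\[
\sum_{j=0}^{M-1}(j+1)\binom{5j+4}{2}\le\frac{25}{2}\sum_{i=1}^Mi^3=\frac{25}{8}M^2(M+1)^2<800e^4.
\]
So condition (b) of Theorem~\ref{criterion} holds, and condition (a) must fail for $\Sigma=\Sigma_T$. Thus some set of $k$ points of $T\setminus\Sigma_T$ imposes dependent conditions on $|2K|$. Let $Z$ be a minimal dependent subset. It is nonempty and has the Cayley--Bacharach property for $|2K|$.

We now follow \cite{Re88, BS91}; see also \cite{La97}. The Cayley--Bacharach property gives a vector bundle $\mathcal E$ in an extension
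\[
0\longrightarrow\OO_T\longrightarrow\mathcal E\longrightarrow\mathcal I_Z(K)\longrightarrow0.
\]
We have $c_1^2-4c_2=K^2-4|Z|>0$. By Bogomolov's theorem there is an invertible subsheaf $\OO_T(K-D)\subset\mathcal E$ such that
\[
(K-2D)^2\ge K^2-4|Z|,\qquad (K-2D)\cdot H>0\quad\text{for every ample }H.
\]
Since $(K-D)\cdot H>0$, this subsheaf maps nontrivially to $\mathcal I_Z(K)$. So we may take $D$ effective and containing $Z$.

The first inequality says $K\cdot D-D^2\le|Z|$. The second gives $2K\cdot D\le K^2$, and the Hodge index theorem then gives
\[
D^2\le\frac{(K\cdot D)^2}{K^2}\le\frac{K\cdot D}{2}.
\]
Hence $K\cdot D\le2|Z|\le2k$. As $K$ is nef, any component $C$ of $D$ through a point of $Z$ has the required property.
\end{proof}

\begin{Thm}\label{surface}
Let $S$ be a smooth projective surface carrying a sweeping family of degree $d$ that is not of general type. Then
\[
\cg(S)\le5000\,d^4.
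\]
\end{Thm}

\begin{proof}
Let $d=ae$ and $S\dashleftarrow S'\dashrightarrow T$ be as in Lemma~\ref{blocks}. By \eqref{cgcover}, it is enough to prove $\cg(T)\le5000e^4$.

A surface that is not of general type has covering gonality at most $2$. This follows from the classification of surfaces and, for K3 surfaces, from the Bogomolov--Mumford theorem; see \cite[Section 1]{CM25}. So we may assume that $T$ is minimal of general type, and apply Proposition~\ref{curves}.

Suppose that $K^2\le4k$. Since $P_2\ge2$, a very general point of $T$ lies on a component $C$ of a bicanonical divisor. Then $K\cdot C\le2K^2$, and $C^2\le4K^2$ by the Hodge index theorem. Thus
\[
p_a(C)\le3K^2+1\le12k+1.
\]
Suppose instead that $K^2>4k$. Then the curve $C$ of Proposition~\ref{curves} satisfies $C^2\le4k^2/K^2<k$, and again $p_a(C)\le12k+1$.

In both cases $C\not\subset\Sigma_T$. A curve of genus $g$ has gonality at most $(g+3)/2$, so \eqref{moving} gives
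\[
\cg(T)\le6k+2\le5000e^4.\qedhere
\]
\end{proof}

\begin{Thm}\label{structure}
Let $S$ be a smooth projective surface carrying a sweeping family $W$ of degree $d$ that has no quotient of general type. Then $S$ is dominated by a surface $S'$ satisfying one of the following.
\begin{enumerate}[(i)]
\item $\irr(S')\le10^8d^8$.
\item $S'$ has a dominant rational map of degree at most $d$ to a surface of Kodaira dimension $0$ or $1$.
\end{enumerate}
\end{Thm}

\begin{proof}
Take $S'$, $T$ and $d=ae$ from Lemma~\ref{blocks}.

We first show, by the argument of \cite{AH91}, that every smooth projective curve $B$ dominated by $T$ has $\gon(B)\le2e$. The induced map $W\dashrightarrow\Sym^eB$ is nonconstant. If its image is contained in a linear system, then $\gon(B)\le e$. Otherwise, the closure $A$ of the image of $W$ in $\operatorname{Pic}^e(B)$ has positive dimension. By Ueno's theorem \cite[Theorem 10.9]{Ue75}, the quotient of $A$ by its connected stabilizer is of general type, so it is a point. Hence $A$ is a translate of an abelian subvariety. Fix $\xi\in A$. The decompositions $2\xi=(\xi+t)+(\xi-t)$ give infinitely many effective divisors of class $2\xi$. Thus $\gon(B)\le2e$.

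If $T$ has Kodaira dimension $0$ or $1$, then (ii) holds. If $T$ is birational to $B\times\PP^1$, then $\irr(T)\le2e$.

Now let $T$ be minimal of general type, and put $k=800e^4$. Suppose that $K^2\le4k^2$. Since $|5K|$ is birational \cite{Bo73},
\[
\irr(T)\le25K^2\le100k^2\le10^8e^8.
\]
Suppose that $K^2>4k^2$. Then the moving curve $C$ of Proposition~\ref{curves} satisfies $0\le C^2\le4k^2/K^2<1$. So its deformations are the fibers of a fibration $T\to B$, whose genus $g\ge2$ satisfies $2g-2=K\cdot C\le2k$. Two independent canonical forms on the generic fiber give a map $T\dashrightarrow B\times\PP^1$ of degree at most $2k$. Therefore $\irr(T)\le4ke\le10^8e^8$.

Since $\irr(S')\le a\irr(T)$, alternative (i) holds in all these cases.
\end{proof}

\begin{Cor}\label{cover}
Let $Z$ be a variety of any dimension with no quotient of general type, for example an abelian, Calabi--Yau or hyperk\"ahler variety. Let $Y\dashrightarrow Z$ be dominant and generically finite of degree $d$. Then every smooth projective surface $S$ dominated by $Y$ satisfies $\cg(S)\le5000d^4$ and the conclusion of Theorem~\ref{structure}.
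\end{Cor}

\begin{proof}
By Lemma~\ref{fromcover}, $Z$ dominates a sweeping family on $S$ of degree at most $d$. This family has positive dimension and no quotient of general type. Apply Theorems~\ref{surface} and~\ref{structure}.
\end{proof}

\begin{Ex}\label{linear}
Let $S\subset\PP^3$ be a smooth surface of degree $d\ge4$. The lines of $\PP^3$ cut out a unirational sweeping family of degree $d$, and $\cg(S)\ge d-2$ by \cite{BDELU}. So the bound in Theorem~\ref{surface} must grow at least linearly in $d$.
\end{Ex}

\begin{Ex}
Let $S\subset\PP^{r+2}$ be a general complete intersection of $r$ hypersurfaces of large degree $m$. By \cite[Theorem B]{CCZ24},
\[
\cg(S)>(m-6\sqrt m)(m-1)^{r-1}.
\]
For fixed $r$, Theorem~\ref{surface} shows that all sweeping families on $S$ are of general type up to a degree of order $m^{r/4}$. When $r\ge5$ this exceeds the range suggested by $K_S=\OO_S(rm-r-3)$, which is linear in $m$.
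\end{Ex}

\section{Varieties of higher dimension}

In higher dimension we replace Reider's method by Seshadri constants. For an ample $\mathbb Q$-Cartier divisor $L$ and distinct smooth points $y_1,\ldots,y_t$, put
\[
\varepsilon(L;y_1,\ldots,y_t)=\inf_C\frac{L\cdot C}{\sum_i\operatorname{mult}_{y_i}C},
\]
where $C$ runs over the irreducible curves through at least one $y_i$. We use three known results.
\begin{enumerate}[(1)]
\item A variety of general type has a canonical model \cite{BCHM}.
\item There is an integer $r_n$ such that $|r_nK|$ is birational for every $n$-fold of general type \cite{HM06, Ta06, Ts06}.
\item If $(L^j\cdot V)^{1/j}\ge j\alpha$ for every subvariety $V$ of dimension $j\ge1$ through a very general point, then $\varepsilon(L;y)\ge\alpha$ for very general $y$ \cite[Theorem 3.1]{EKL95}.
\end{enumerate}

\begin{Lem}\label{seshadri}
Let $T$ be a smooth projective $n$-fold of general type, let $k\ge2$, and assume $\cg(T)>(n^2r_nk)^n$. Then condition (a) of Theorem~\ref{criterion} holds, and
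\[
P_m\le\bigl(2(2n)^n+n\bigr)\,m^nP_2\qquad\text{for all }m\ge2.
\]
\end{Lem}

\begin{proof}
Both assertions are birational, so we work on the canonical model, where $K$ is ample. Put
\[
v=K^n,\qquad\gamma=\cg(T),\qquad\alpha=\frac{\gamma^{1/n}}{nr_n}>nk.
\]

Let $V$ be a subvariety of dimension $j\ge1$ through a very general point. The system $|r_nK|$ maps $V$ birationally onto a variety of degree at most $r_n^jK^j\cdot V$. The curve sections of this variety have gonality at most its degree. By \eqref{moving}, $r_n^jK^j\cdot V\ge\gamma$. Hence $(K^j\cdot V)^{1/j}\ge n\alpha$, and (3) gives $\varepsilon(K;y)\ge\alpha$ for all $y$ outside a countable union $\Sigma$ of proper closed subsets. We include the singular locus in $\Sigma$.

Suppose that $\varepsilon(K;y_1,\ldots,y_t)>n$. Let $\mu$ be the blow-up of these points, with exceptional divisor $E$. For $m\ge2$ the divisor $(m-1)\mu^*K-nE$ is nef and big. The Kawamata--Viehweg vanishing theorem gives $H^1(m\mu^*K-E)=0$, so the points impose independent conditions on $|mK|$.

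Any $k$ distinct points outside $\Sigma$ have Seshadri constant at least $\alpha/k>n$. This proves (a). It also shows that $|mK|$ is birational for $m\ge2$. Its image is nondegenerate of degree at most $m^nv$, so
\begin{equation}\label{upper}
P_m\le m^nv+n.
\end{equation}

To bound $P_2$ from below, we use an argument of K\"uchle \cite{Ku96}. Choose $(y_1,\ldots,y_t)$ generic over a countable field over which the canonical model and $\Sigma$ are defined. Let $C$ be an irreducible curve passing through exactly $p\ge2$ of these points. Order them so that the multiplicities satisfy $m_1\ge\cdots\ge m_p>0$.

For every $\beta<(v/t)^{1/n}$, a parameter count gives an effective $\mathbb Q$-divisor $D\sim_{\mathbb Q}K$ with multiplicity at least $\beta$ at $y_1,\ldots,y_{p-1}$. We may take $D$ defined over the field generated by these points. Then $y_p\notin D$, so $C\not\subset D$, and
\[
K\cdot C\ge\beta\sum_{i<p}m_i\ge\frac\beta2\sum_{i\le p}m_i.
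\]
Curves through only one of the points are controlled by $\alpha$. Therefore
\[
\varepsilon(K;y_1,\ldots,y_t)\ge\min\left\{\alpha,\ \tfrac12(v/t)^{1/n}\right\}.
\]
It follows that $P_2\ge t$ for every positive integer $t<v/(2n)^n$. Since also $P_2\ge1$, we get $v\le2(2n)^nP_2$. Together with \eqref{upper}, this proves the lemma.
\end{proof}

\begin{Thm}\label{higher}
For every $n\ge1$ there is a constant $c_n$ with the following property. Let $X$ be a smooth projective $n$-fold carrying a sweeping family of degree $d$ that is not of general type. Then one of the following holds.
\begin{enumerate}[(i)]
\item $\cg(X)\le c_nd^{2n^2}$.
\item $X$ is dominated by an $n$-fold that has a dominant rational map, of degree dividing $d$, to an $n$-fold that is not of general type.
\end{enumerate}
\end{Thm}

\begin{proof}
Take $X'$, $T$ and $d=ae$ from Lemma~\ref{blocks}. If $T$ is not of general type, then (ii) holds. Assume that $T$ is of general type.

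Choose an integer $b_n\ge2$ such that, for all $e\ge1$,
\[
\bigl(2(2n)^n+n\bigr)\sum_{j=0}^{4e-4}\binom{j+n-1}{n-1}\bigl((4n-3)j+4\bigr)^n<b_ne^{2n},
\]
and put $k=b_ne^{2n}$. If $\cg(T)>(n^2r_nk)^n$, then Lemma~\ref{seshadri} gives both conditions of Theorem~\ref{criterion}. The family would then be of general type, a contradiction. Hence
\[
\cg(X)\le a\cg(T)\le(n^2r_nb_n)^n\,d^{2n^2}.\qedhere
\]
\end{proof}

\begin{Rmk}
Threefolds of Kodaira dimension $-\infty$, $1$ or $2$ have covering gonality at most $2$. So for $n=3$ the bound (i) holds unless $X$ is dominated by a cover of degree at most $d$ of a threefold of Kodaira dimension zero.
\end{Rmk}

\section{Points of bounded degree}

The Bombieri--Lang conjecture asserts that the rational points of a positive-dimensional variety of general type over a number field are not Zariski dense. For a variety over a number field, $\cg$ and $\irr$ denote the invariants of the associated complex variety.

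\begin{Thm}\label{arith}
Assume the Bombieri--Lang conjecture. Let $X$ be a smooth projective geometrically irreducible variety of dimension $n\ge1$ over a number field $F$. Assume that its closed points of degree at most $d$ are Zariski dense. Then $X_{\mathbb C}$ carries a sweeping family of degree at most $d$ that has no quotient of general type, so Theorem~\ref{higher} applies to it. If $X$ is a surface, then
\[
\cg(X)\le5000\,d^4,
\]
and the conclusion of Theorem~\ref{structure} holds.
\end{Thm}

\begin{proof}
After decreasing $d$, we may assume that the points of degree exactly $d$ are dense. They define $F$-points of the open subset of reduced cycles in $\Sym^dX$. Take the closure of these $F$-points in that open subset. Some irreducible component $Z$ of the closure has the property that its cycles cover a dense subset of $X$. The set $Z(F)$ is dense in $Z$, so $Z$ is geometrically irreducible.

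The variety $Z_{\mathbb C}$ has no quotient of general type. Indeed, general type is preserved in smooth families \cite{Si98}, so such a quotient would specialize to one defined over a number field. The latter would have dense rational points, contrary to the conjecture.

The incidence cover of $Z_{\mathbb C}$ is finite \'etale of degree $d$. One of its components $Y$ dominates $X_{\mathbb C}$. Now apply Lemma~\ref{fromcover} to $Y\to Z_{\mathbb C}$. The assertions on surfaces follow from Theorems~\ref{surface} and~\ref{structure}.
\end{proof}

For a surface $S$ over a number field, let $\delta(S)$ be the least $d$ such that the points of degree at most $d$ are dense over some finite extension. Let $\uirr(S)$ be the minimum of $\irr(S')$ over all complex surfaces $S'$ dominating $S$.

\begin{Cor}
Assume the Bombieri--Lang conjecture. Then
\[
\min\left\{\tfrac12\cg(S),\ \tfrac1{10}\uirr(S)^{1/8}\right\}\le\delta(S)\le\uirr(S).
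\]
\end{Cor}

\begin{proof}
Alternative (ii) of Theorem~\ref{structure} implies $\cg(S)\le2d$, by \eqref{cgcover}. So the lower bound follows from Theorem~\ref{arith}.

The upper bound is unconditional. Specialize maps $S\dashleftarrow S'\dashrightarrow\PP^2$ that compute $\uirr(S)$ to a number field, and take the images in $S$ of the fibers over rational points of $\PP^2$.
\end{proof}

For curves the bound is linear in $d$. For surfaces, Theorem~\ref{surface} and Example~\ref{linear} place the best exponent between $1$ and $4$.

\begin{Question}
Is there a constant $c$ such that $\cg(S)\le cd$ for every surface $S$ carrying a sweeping family of degree $d$ that is not of general type?
\end{Question}

\end{document}
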